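\documentclass[11pt]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
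\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\fk}{\mathfrak k}
\newcommand{\bk}{\boldsymbol\kappa}
\newcommand{\Pol}{\mathrm{Pol}}
\newcommand{\PU}{\mathrm{PU}}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\HT}{HT}
\DeclareMathOperator{\Sp}{Sp}

\begin{document}

\title{Nonvanishing of diagonal cycles over ordinary Rankin--Selberg eigenvarieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Liu bounded the Selmer group over the ordinary eigenvariety of $\mathrm U(n-1,1)\times\mathrm U(n,1)$ on the components where the Bessel period, a $p$-adic family of diagonal cycles, is nonzero. For every $n\geq2$, we prove this nonvanishing with density one in families whose weights grow at a compact place. The proof has two parts: a reciprocity law that detects the Bessel period by a central $L$-value just outside the interlacing range, and a density one nonvanishing theorem for these $L$-values.
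\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

For a conjugate self-dual motive of root number $-1$, the Beilinson--Bloch--Kato conjecture predicts an algebraic cycle with nonzero class in the Selmer group. For Rankin--Selberg motives of $\GL_n\times\GL_{n+1}$, the candidate is the diagonal cycle on a product of unitary Shimura varieties. Much is known once its class is assumed to be nonzero. Under suitable hypotheses the Selmer group then has rank one \cite{LTXZZ,LS}, and one divisibility in Iwasawa's main conjecture holds, both in anticyclotomic towers \cite{LTX} and over the ordinary eigenvariety \cite{Liu}. In the last setting, the assumption is that the Bessel period $\bk$, which interpolates the diagonal cycles, is nonzero on the component in question.

For $n=1$, nonvanishing of this kind is Mazur's conjecture on Heegner points, proved by Cornut and Vatsal \cite{Cor,Vat}. Their method uses the fact that the diagonal subgroup is a torus. For $n\geq2$, the anticyclotomic analogue is conjectured in \cite{Liu23}, and we know of no general result in the literature. In this article we prove, in every rank, that $\bk$ is nonzero for almost all members of a natural collection of Hida families.

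Fix an integer $n\geq2$ and a CM field $F\subset\C$ with maximal real subfield $F^+\neq\Q$. Let $\tau_0$ be the default real place of $F^+$ and $\tau$ another one. Let $V_n$ be a hermitian space over $F$ of signature $(n-1,1)$ at $\tau_0$ and $(n,0)$ elsewhere. Put $V_{n+1}=V_n\oplus F\cdot1$, $H=\mathrm U(V_n)$ and $G=\mathrm U(V_{n+1})$. The associated towers of Shimura varieties $Y\to X$ are projective, of dimensions $n-1$ and $n$. Let $\Pol_k$ and $\Pol'_l$ be the symmetric powers of the standard representations of $G(F^+_\tau)$ and $H(F^+_\tau)$, so that $\Pol_k|_H=\bigoplus_{l\leq k}\Pol'_l$. Viewing them as flat bundles, put
\[
\cA_k=\varinjlim H^0(X_\C,\Omega^n_X\otimes\Pol_k),\qquad
\cA'_l=\varinjlim H^0(Y_\C,\Omega^n_X|_Y\otimes\Pol'_l).
\]
A \emph{wall pair} $(\sigma,\pi)$ consists of irreducible constituents $\sigma\subset\cA'_l$ and $\pi\subset\cA_k$, with $l\leq k$, that are tempered at all finite places. Its weight at $\tau_0$ is one step outside the interlacing range. The pair is \emph{distinguished} if $\Hom_{H(F^+_w)}(\pi_w,\sigma_w)\neq0$ for every finite place $w$. This local condition is automatic at split places and at unramified places.

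We now specify the families. Fix the following data.
\begin{itemize}
\item A finite set $\Sigma$ of finite places of $F^+$, containing those above $2$ and above the primes ramified in $F$.
\item Sufficiently small levels $K=\prod K_w$ and $K'=\prod K'_w$ for $G$ and $H$. For $w\notin\Sigma$, the groups $K'_w$ and $K_w$ are the stabilizers of a self-dual lattice $\Lambda_w$ and of $\Lambda_w\oplus O_{F_w}\cdot1$.
\item A prime $\ell>n+1$ that splits completely in $F$ and has exactly one place $v$ above it in $\Sigma$.
\item Smooth characters $\chi=(\chi_0,\dots,\chi_n)$ of $\Z_\ell^\times$ such that $\chi_a/\chi_b$ has conductor at least $\ell^4$ for $a\neq b$.
\end{itemize}
Let $\cF_k$ be the set of tempered $\pi\subset\cA_k$ with $\pi^K\neq0$ such that $\pi_v$ has \emph{type $\chi$}, that is, is induced from characters extending the $\chi_a$. Let $\cF'_l$ be the set of tempered $\sigma\subset\cA'_l$ with $\sigma^{K'}\neq0$. These sets have orders of magnitude $k^n$ and $l^{n-1}$. Accordingly, we call a subset of $\bigcup_l\cF'_l$ \emph{negligible} if it has $o(x^n)$ members with $l\leq x$.

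In Definition \ref{de:ord} we define the \emph{ordinary primes} $(p,\iota)$ of a wall pair. Ordinarity is imposed only at the $p$-adic place $u$ that corresponds to $\tau_0$. At such a prime, the pair gives a point $x(\sigma,\pi)$ of the eigenvariety of \cite{Liu} with $\lozenge^+=\{u\}$, which has dimension $2n+1$. Lemma \ref{le:local} provides a level $K^\circ\subset K'\times K$ that depends only on $K'\times K$ and differs from it only at $\Sigma$. We write $\bk$ for the Bessel period of \cite[\S7]{Liu} with level $K^\circ$ away from $u$.

\begin{theorem}\label{th:main}
There is a negligible set $\cE\subset\bigcup_l\cF'_l$ with the following property. Let $\sigma\in\cF'_l\setminus\cE$. For all but $O_\sigma(k^{n-1})$ of the $\pi\in\cF_k$ such that $(\sigma,\pi)$ is distinguished, and for every ordinary prime of $(\sigma,\pi)$, the class $\bk$ is nonzero at $x(\sigma,\pi)$ and is non-torsion on an irreducible component $\mathscr C$ of the eigenvariety through that point.
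\end{theorem}

\begin{corollary}\label{co:main}
Let $\mathscr C$ be as in Theorem \ref{th:main}.
\begin{enumerate}
\item At all classical points of $\mathscr C$ of trivial weight at $u$, outside a proper closed subset, the $p$-adic Abel--Jacobi class of the diagonal cycle is nonzero.
\item If hypotheses (i)--(iv) of \cite[Theorem 11.5]{Liu} hold, then the Selmer group and the dual Selmer group have generic rank one over $\mathscr C$, and the divisibility of that theorem holds on the tempered locus of $\mathscr C$.
\end{enumerate}
\end{corollary}

Theorem \ref{th:main} follows from the next two results.

\begin{theorem}\label{th:criterion}
Let $(\sigma,\pi)\in\cF'_l\times\cF_k$ be a distinguished wall pair with $L(\frac12,\pi\times\sigma^\vee)\neq0$. Then $\bk$ is nonzero at $x(\sigma,\pi)$ for every ordinary prime of the pair.
\end{theorem}

\begin{theorem}\label{th:density}
There is a negligible set $\cE$ such that, for $\sigma\in\cF'_l\setminus\cE$,
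\[
\#\{\pi\in\cF_k:(\sigma,\pi)\text{ is distinguished and }L(\tfrac12,\pi\times\sigma^\vee)=0\}=O_\sigma(k^{n-1}).
\]
\end{theorem}

\begin{remark}
The exceptional sets do not depend on $p$. One may also fix $p$ in advance and put $u$ in $\Sigma$. Ordinarity is then not a thin condition, because $k$ and $l$ vary at a different place. For instance, the forms of trivial weight at $\tau_0$ that are Steinberg at $u$ are ordinary, and they make up a positive proportion.

The theorem does not give nonvanishing on every component. It requires the ramified type at $v$, and it lets $k$ grow with $\sigma$ fixed. The reverse divisibility in the main conjecture is not addressed.
\end{remark}

We outline the proofs. In \S\ref{s:rec} we compute a Hodge--Tate component of $\bk$ at a wall point on a single Serre--Tate disc, and find the restriction of a holomorphic form from $X$ to $Y$. The computation follows the pattern of the reciprocity laws of Wiles and Kato \cite{Kato}; see \cite{BS} for a recent local argument of this kind on modular curves. The closest precedents are the laws for Heegner cycles and triple products \cite{BDP,DR}. A law for $\mathrm U(n)\times\mathrm U(n+1)$ is asked for in \cite[\S1.3]{LS}, and holomorphic periods of the relevant kind are interpolated in \cite{Har,HHY}.

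In \S\ref{s:family} we place almost all of $\bigcup_k\cF_k$, with all its slopes, on finitely many irreducible $\ell$-adic affinoids. On each of them, the period against a fixed $\sigma$ vanishes identically or rarely. This construction was suggested by the regularity of slopes found in \cite{LWX}. In \S\ref{s:corr} we exclude identical vanishing for almost all $\sigma$ by an archimedean argument. That argument borrows the microlocal viewpoint of \cite{NV}, the Hecke averaging of \cite{BLL}, and the idea of mixing bimodules from the work of Popa.

\section{Some preliminaries}

In this section, we collect the automorphic and geometric facts that will be used. We write $G_w=G(F^+_w)$ and $G_f=G(\mathbb A^\infty_{F^+})$, and likewise for $H$. Restriction of forms, followed by projection of coefficients, gives $\res\colon\cA_k\to\cA'_l$. This map is zero if $k<l$. The \emph{period} of a wall pair is the form $\langle\res\phi,\beta\rangle$ on $\pi\otimes\sigma^\vee$.

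As in \cite{Liu}, we use the endoscopic classification \cite{Mok,KMSW}. Together with \cite{Car}, it gives (A1) below. Statement (A2) is the Ichino--Ikeda formula \cite{BPLZZ,BPCZ}.
\begin{itemize}
\item[(A1)] Each irreducible constituent of $\cA_k$ or $\cA'_l$ has an Arthur parameter. The parameter depends only on almost all local components, and it determines the components at split places. If it is generic, the constituent is tempered and has multiplicity one. Otherwise the Satake parameter at each unramified split place $w$ has an entry of absolute value at least $\|w\|^{1/2}$.
\item[(A2)] The period of a wall pair is nonzero if and only if the pair is distinguished and $L(\frac12,\pi\times\sigma^\vee)\neq0$. It is then the product of the local invariant forms, each of which is unique up to a scalar.
\end{itemize}

For tempered $\pi_w,\sigma_w$ and given levels, let $\Phi_{\pi_w}$ and $\Phi_{\sigma_w}$ be the sums of the diagonal matrix coefficients over orthonormal bases of the fixed vectors. Put
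\[
\cI_w(\pi_w,\sigma_w)=\int_{H_w}\Phi_{\pi_w}(h)\overline{\Phi_{\sigma_w}(h)}\,dh .
\]
The integrand is dominated by a product of Harish-Chandra functions, which is integrable. For $w\notin\Sigma$ and spherical representations, $\cI_w>0$ by the unramified computation in \cite{HarN}.

\begin{lemma}\label{le:local}
Let $w\in\Sigma$. The irreducible tempered representations of $G_w$ of level $K_w$, and those of $H_w$ of level $K'_w$, can be divided into finitely many \emph{classes} with the following properties.
\begin{enumerate}
\item The members of a class have the form $I(\lambda)=\Ind_Q(\varsigma\otimes\lambda)$. Here the parabolic $Q$ and the tempered representation $\varsigma$ are fixed, and $\lambda$ is a unitary unramified character.
\item Whether a pair is distinguished at $w$ depends only on its classes.
\item For some level $K_w^\circ\subset K'_w\times K_w$, the integral $\cI_w$ is bounded below by a positive constant on distinguished pairs.
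\end{enumerate}
\end{lemma}

\begin{proof}
Only finitely many discrete series of Levi subgroups occur, up to unramified twist. This gives (1) at a split place. At a nonsplit place, a tempered representation is a summand of some $\delta_1\times\dots\times\delta_r\rtimes\delta_0$ with the $\delta_i$ discrete. Each $\delta_i$ has only finitely many conjugate self-dual unramified twists. After the conjugate self-dual factors are absorbed into the last factor, the remaining induction is irreducible \cite{Gol}. This proves (1).

By \cite[Chapter 7]{BP}, the multiplicity of a pair of full induced representations $I(\lambda),I'(\lambda')$ is independent of the unitary characters $\lambda,\lambda'$. It is nonzero exactly when the integral of matrix coefficients is a nonzero form. That form is positive semidefinite and continuous in $(\lambda,\lambda')$. This gives (2), and (3) follows by compactness.
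\end{proof}

Put $\mathbf G=G(F^+_{\tau_0})\times G_f$ and $\Gamma=G(F^+)$, and define $\mathbf H$ and $\Gamma_H$ similarly. We give both compact quotients volume one. An element of $\cA_k$ is a function $\phi\colon\mathbf G\to\Pol_k$ with $\phi(\gamma g)=\gamma\phi(g)$ that is a lowest weight vector in a fixed scalar holomorphic discrete series at $\tau_0$. For each level there is therefore an $f_0\in C_c^\infty(\mathbf G)$, independent of $k$, such that
\begin{equation}\label{eq:mean}
\phi=R(f_0)\phi
\end{equation}
for all $\phi$ of that level. The same applies to $\bigoplus_{l\leq k}\cA'_l$, whose elements are functions $\mathbf H\to\Pol_k$.

Let $\mathfrak X$ and $\mathfrak X'$ be the products over $w\notin\Sigma$ of the spherical unitary duals of $G_w$ and $H_w$.

\begin{lemma}\label{le:planch}
Let $k_r\to\infty$, and let $\omega_r$ be central characters that converge to some $\omega_w$ at each $w\notin\Sigma$.
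\begin{enumerate}
\item Consider the measures $k_r^{-n}\sum\delta_\pi$ on $\mathfrak X$, the sum being over the constituents $\pi\subset\cA_{k_r}$ of level $K$ and central character $\omega_r$. Every weak limit is at most a constant times $\mu=\prod\mu_w$, where $\mu_w$ is the spherical Plancherel probability measure with central character $\omega_w$.
\item The same holds for the constituents of $\bigoplus_{l\leq k_r}\cA'_l$ of level $K'$ and the Plancherel measure $\mu'=\prod\mu'_w$ on $\mathfrak X'$, with no condition on central characters.
\item The space $\cA_k$ has $o(k^n)$ nontempered constituents of level $K$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $f$ be in the spherical Hecke algebra. By \eqref{eq:mean}, $\sum|\hat f(\pi)|^2$ is at most the squared Hilbert--Schmidt norm of $R(f_0*f)$ on the $\Pol_{k_r}$-valued forms with central character $\omega_r$. The character of $\Pol_k$ at a noncentral element is $O(k^{n-1})$. Hence only the center contributes to the limit of the trace formula divided by $k_r^n$, and it contributes a constant times $\int|\hat f|^2d\mu$. Now (1) follows from the Stone--Weierstrass theorem. The proof of (2) is the same, since $H$ meets the center of $G$ trivially. For each $k$ there are boundedly many central characters, so (3) follows from (1) and (A1).
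\end{proof}

Finally we recall the geometry at a split prime; it will be used at both $p$ and $\ell$. Let $p$ be an odd prime that splits completely in $F$, and fix $\iota\colon\C\simeq\C_p$. Let $u$ and $u'$ be the places of $F^+$ induced by $\tau_0$ and $\tau$. Take hyperspecial level at $u$, and put $W=W(\overline{\mathbb F}_p)$. The following facts are standard; see \cite[\S4]{RSZ}, \cite[Chapter III]{HT} and \cite{Katz}.
\begin{itemize}
\item[(M1)] The map $Y\to X$ extends to smooth projective models over $W$. The towers away from $u$ are \'etale and carry the Hecke action.
\item[(M2)] Through the tower at $u'$, the representations $\Pol_k$ and $\Pol'_l$ define \'etale local systems $\cL$ and $\cL'$ on these models. After tensoring with the $p$-adically completed structure sheaf, they become the flat bundles above.
\item[(M3)] Identify $G_u$ suitably with $\GL_{n+1}(\Q_p)$, with basis $e_0,\dots,e_n$ and $H_u=\GL(e_0,\dots,e_{n-1})$. Then the standard local system on $X$ is the Tate module of a one-dimensional $p$-divisible group. On $Y$ this group is $\mathcal G\oplus\Q_p/\Z_p$. The Kodaira--Spencer map identifies $\omega=\omega_{\mathcal G}$ with the conormal bundle of $Y$, equivariantly for $H_f$.
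\item[(M4)] At an ordinary point of $Y$, the completed local ring of $X$ is $W[[t_1-1,\dots,t_n-1]]$, and $Y$ is given by $t_n=1$. The fundamental group of the generic fiber acts by
\[
ge_0=\epsilon(g)e_0,\qquad ge_i=e_i+b_i(g)e_0\quad(1\leq i\leq n),
\]
where $\epsilon$ is the cyclotomic character and $b_i$ is the Kummer cocycle of $t_i$. The generator of $\omega$ determined by $e_0$ corresponds to $\pm d\log t_n$.
\end{itemize}

\section{A reciprocity law on the wall}\label{s:rec}

In this section, we prove Theorem \ref{th:criterion}. Fix a wall pair $(\sigma,\pi)$ and keep the notation of (M1)--(M4).

Choose a Borel subgroup $B=B_n\times B_{n+1}$ of $H_u\times G_u$ that meets the diagonal $H_u$ trivially. For a character $\delta$ of a Borel subgroup, let $\Ind^{\rm ct}\delta$ be the space of continuous functions with $f(gb)=\delta(b)^{-1}f(g)$, under left translation. Let $\Ind^{\rm sm}\delta$ be its smooth part. Choose a vector $\mathbf l_0\in\Q_p^n$ on which $B_n$ acts by a character $\vartheta$, and an eigen-covector $\mathbf h_0$ of $B_{n+1}$. Put $\mathbf l(g)=g\mathbf l_0$ on $H_u$ and $\mathbf h(g)=\mathbf h_0\circ g^{-1}$ on $G_u$.

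\begin{definition}\label{de:ord}
We call $(p,\iota)$ an \emph{ordinary prime} of $(\sigma,\pi)$ if the following conditions hold.
\begin{enumerate}
\item The prime $p\neq\ell$ is odd and splits completely in $F$, and $\Sigma$ contains no $p$-adic place other than possibly $u$.
\item We have $\pi_u\simeq\Ind^{\rm sm}\delta_{n+1}$ and $\sigma_u^\vee\simeq\Ind^{\rm sm}(\delta_n\vartheta)$, where $\delta_n$ and $\delta_{n+1}$ take $p$-adic unit values.
\item The residual data $\gamma$ of $(\sigma^\vee,\pi)$ satisfy (G1) and (G2) of \cite[Assumption 4.7]{Liu}, under which $\bk$ is constructed. That is, the residual Rankin--Selberg representation is absolutely irreducible, and cohomology localized at $\gamma$ is concentrated in the middle degree.
\end{enumerate}
\end{definition}

Fix an ordinary prime. We work over a large finite extension $E$ of $\Q_p$, and we choose lattices without comment when reducing modulo $p^m$. Let $\cT$ be the Tate module of $\mathcal G$, and put
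\[
\rho=\Hom_{G_f}(\pi,H^n(\overline X,\cL)),\qquad
\rho'=\Hom_{H_f}(\sigma^\vee,H^{n-1}(\overline Y,\cT\otimes\cL'^\vee)).
\]
Both spaces are nonzero by Matsushima's formula. Let $\widetilde H_X$ and $\widetilde H_Y$ be the middle cohomology groups of $\cL$ and $\cL'^\vee$, completed at $u$ and localized at $\gamma$. The map $\beta\mapsto\beta\mathbf l$ embeds $\sigma_u^\vee$ in $\Ind^{\rm ct}\delta_n\otimes\Q_p^n$. By condition (2) and the adjunction for ordinary parts \cite[Theorem 4.4.6]{Eme}, the tautological maps extend to continuous equivariant maps
\begin{equation}\label{eq:ext}
\rho\otimes\pi^u\otimes\Ind^{\rm ct}\delta_{n+1}\to\widetilde H_X,\qquad
\rho'\otimes\sigma^{u,\vee}\otimes\Ind^{\rm ct}\delta_n\to\widetilde H_Y .
\end{equation}

Put $\delta=\delta_n\boxtimes\delta_{n+1}$. Let $\fk\subset H_u\times G_u$ be an open compact subgroup with $\delta\equiv1\bmod p^m$ on $\fk\cap B$. Denote by $1_\fk$ the section of $\Ind^{\rm ct}\delta$ modulo $p^m$ that is supported on $\fk B$ and equals $1$ on $\fk$. These sections are compatible under the transfer maps of \cite[\S3]{Liu}. Hence each $K^\circ$-fixed vector $a\in\sigma^{u,\vee}\otimes\pi^u$ defines a map from the module of ordinary distributions to $(\rho'\otimes\rho)^\vee(1-n)$. The Hecke algebra and the torus act on this map by a character, and that character is the point $x=x(\sigma,\pi)$. We write $\bk_x(a)$ for the image of $\bk$.

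By (G2), a Galois equivariant map from $\rho$ to the localized geometric cohomology of $X$ is the same as a class in the localized group $H^n(X_{\Q_p},\rho^\vee\otimes-)$. Thus \eqref{eq:ext} attaches such a class $c(\Phi)$ to every vector $\Phi$, possibly with coefficients and modulo $p^m$, that is fixed by an open compact subgroup. The construction commutes with pullbacks, traces and translations. The same holds on $Y$.

Let $\pi^\circ\subset\pi$ consist of the vectors supported, at $u$, where $\mathbf h(e_n)\neq0$. For $\phi\in\pi^\circ$, consider the continuous section $\phi\,\mathbf h|_{\Q_p^n}/\mathbf h(e_n)$, with values in the dual of $\Q_p^n$. It is fixed by an open subgroup of $H_u$, and modulo $p^m$ also by a principal congruence subgroup of $G_u$. Restricting its classes to $Y$ and letting $m\to\infty$, we obtain an $H_f$-equivariant map
\[
r\colon\pi^\circ\to\varinjlim H^n(Y_{\Q_p},\rho^\vee\otimes\cT^\vee\otimes\cL').
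\]
For $\beta\in\sigma^\vee$, cup product with $c(\beta\mathbf l)$ and the trace map, normalized by volume, give an element $\langle r(\phi),\beta\rangle$ of $H^1(\Q_p,(\rho'\otimes\rho)^\vee(1-n))$.

Fix an open compact subgroup $H_0$ of the diagonal $H_u$. Let $\psi\in\sigma_u^\vee\otimes\pi_u$ be the smooth section supported on $H_0B$ and equal to $1$ on $H_0$. The functions $\mathbf h(\mathbf l)$ and $\mathbf h(e_n)$ are $H_u$-invariant eigenfunctions of $B$, so they have no zeros on the open orbit $H_uB$. In particular we can write $a\otimes\psi=\sum_i\beta_i\otimes\phi_i$ with $\phi_i\in\pi^\circ$.

\begin{lemma}\label{le:special}
The localization of $\bk_x(a)$ along $F\to\Q_p$ is a nonzero multiple of $\sum_i\langle r(\phi_i),\beta_i\rangle$.
\end{lemma}

\begin{proof}
Take $\fk=\fk_H(\fk\cap B)$ with $\fk_H=\fk\cap H_u\subset H_0$. By the construction in \cite[\S7]{Liu}, $\bk_x(a)$ modulo $p^m$ is the pairing of the Abel--Jacobi class of $Y_{\fk_H}$ with $a\otimes1_\fk$. By the projection formula, its localization is, up to sign, the trace over $Y_{\fk_H}$ of the restriction of $c(a\otimes1_\fk)$. Taking the trace down to level $H_0$ replaces $1_\fk$ by $\sum_{h\in H_0/\fk_H}h1_\fk$. This sum is the reduction of the section of $\Ind^{\rm ct}\delta$ supported on $H_0B$ and equal to $1$ on $H_0$. That section is a nonzero constant times $\psi\,\mathbf h(\mathbf l)/\mathbf h(e_n)$, and the lemma follows.
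\end{proof}

Let $L$ be a large finite extension of $W[1/p]$ containing $E$. For a smooth rigid space over $L$, with projection $\nu$ from the pro-\'etale site, one has
\[
R^j\nu_*\widehat\cO(j)=\Omega^j,\qquad R^{j+1}\nu_*\widehat\cO(j)=\Omega^j\cdot\log\epsilon .
\]
Here the Kummer class $\{t\}$ of a unit corresponds to $d\log t$; see \cite[\S6]{Sch}. By the Hodge--Tate decomposition, we can choose $\eta\in(\rho\otimes\C_p(n))^{\mathrm{Gal}(\overline L/L)}$ such that the induced map $\rho^\vee\to\widehat\cO(n)$ sends $c(\phi)$ to the holomorphic form $\phi$, for every $\phi\in\pi$. Combining $\eta$ with the Hodge--Tate quotient $\cT^\vee\to\omega\otimes\widehat\cO(-1)$ gives an $H_f$-equivariant map
\[
\HT\colon\varinjlim H^n(Y_{\Q_p},\rho^\vee\otimes\cT^\vee\otimes\cL')\to
\varinjlim H^0(Y_L,\Omega_Y^{n-1}\otimes\omega\otimes\Pol'_l)\subset\cA'_l .
\]
It is compatible with enlarging $L$.

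\begin{lemma}\label{le:disc}
Let $R=\cO_L[[T_1-1,\dots,T_d-1]]$, with the $p$-adic topology, and let $D=\mathrm{Spa}(R[1/p],R)$. Put $\{T\}=\{T_1\}\cup\dots\cup\{T_d\}$. Multiplication by $\{T\}$ and by $\{T\}\cup\log\epsilon$ defines maps
\[
R\to H^d(D,\widehat\cO^+(d)),\qquad R\to H^{d+1}(D,\widehat\cO^+(d)),
\]
whose kernels and cokernels are killed by a power of $p$.
\end{lemma}

\begin{proof}
This is the usual computation of Tate and Faltings; compare \cite[Lemmas 4.10, 5.5]{Sch}. Adjoining all $p$-power roots of unity and of the $T_i$ gives an affinoid perfectoid cover, with group $\Z_p(1)^d\rtimes\mathrm{Gal}(L_\infty/L)$. Its ring is the completed sum of the modules $(R\widehat\otimes\cO_{\widehat L_\infty})T^\alpha$ with $\alpha\in(\Z[1/p]\cap[0,1))^d$. For $\alpha\neq0$, the cohomology of $\Z_p(1)^d$ is killed by $p$. For $\alpha=0$, it is an exterior algebra whose part of degree $j$ is twisted by $-j$. Up to bounded torsion, $\cO_{\widehat L_\infty}(d-j)$ has no Galois cohomology for $j\neq d$, and it has cohomology $\cO_L\oplus\cO_L\log\epsilon$ for $j=d$.
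\end{proof}

\begin{theorem}[Reciprocity law]\label{th:rec}
For $\phi\in\pi^\circ$ we have $\HT(r(\phi))=\pm\res\phi$, with a sign independent of $\phi$.
\end{theorem}

\begin{proof}
Both sides are linear and $H_f$-equivariant. Put $\mathbf x=\mathbf h(e_n)/\mathbf h(e_0)$; the center of $H_u$ scales this function. By cutting up the support of $\phi$ and translating, we may assume that $\mathbf x$ is a unit on the support.

Let $P_\nu$ be the group of matrices as in (M4) with $\epsilon\equiv1$ and $b_i\equiv0$ modulo $p^\nu$. It acts by $g\mathbf x=(\mathbf x+b_n)/\epsilon$, and it fixes $\phi$ when $\nu$ is large. Cut again according to $\mathbf x$ modulo $p^\nu$, and translate by a central unit. We may then assume that $\phi$ is fixed by $P_\nu$ and supported where $\mathbf x\equiv1\bmod p^\nu$. Taking $\nu$ large and adjoining $\mu_{p^\nu}$ to $L$, we may also assume that $\epsilon(\mathrm{Gal}(\overline L/L))=1+p^\nu\Z_p$.

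Let $D$ be the polydisc over $L$ with coordinates $T_i=t_i^{1/p^\nu}$, and let $D'=\{T_n=1\}$. The monodromy group of $D$ is $P_\nu$. By weak approximation, translations away from $u$ are transitive on the connected components of $Y$ at each level. So it suffices to prove the identity on $D'$. The local system $\cL$ is constant on $D$, and we drop it from the notation. On $D'$, the Hodge--Tate quotient of $\cT^\vee$ is evaluation at $e_0$. We must therefore compute the image
\[
r'\in H^n(D',\widehat\cO^+(n-1))
\]
of the classes of $\phi\,\mathbf x^{-1}\otimes e_0^\vee$. Here we have scaled $\phi$ so that all sections of at most its supremum norm have integral classes. This is possible by the continuity of \eqref{eq:ext}.

For $m\geq\nu$, let $\phi_m$ be the product of $\phi$ with the indicator function of $\{\mathbf x\equiv1\bmod p^m\}$. It is fixed by the subgroup of $P_\nu$ where $b_n\equiv\epsilon-1\bmod p^m$. Write $\zeta_m=e_0\bmod p^m$. That subgroup defines the cover $D_m\to D$ obtained by adjoining
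\[
S=\zeta_m^{-1}t_n^{1/p^m},\qquad S^{p^{m-\nu}}=\zeta_\nu^{-1}T_n .
\]
Thus $D_m$ is again a polydisc over $L$, with coordinates $T'=(T_1,\dots,T_{n-1})$ and $S$. Its fiber over $D'$ is the base change of $D'$ to $L_m=L(\zeta_m)$, embedded by $S=\zeta_m^{-1}$. All the $D_m$ are isomorphic. So Lemma \ref{le:disc} gives an integer $A$, independent of $m$, and integral power series $F_m$ such that
\[
p^Ac(\phi_m)=F_m\,\{T'\}\cup\{S\}\quad\text{in }H^n(D_m,\widehat\cO^+(n)).
\]

We use this identity twice. First, $\phi$ is the sum of the translates of $\phi_m$, and $d\log S=p^{-m}d\log t_n$. Therefore
\begin{equation}\label{eq:form}
p^A\phi|_{D'}=p^{-m}\,\mathrm{Tr}_{L_m/L}F_m(T',\zeta_m^{-1})\;d\log T'\wedge d\log t_n .
\end{equation}

Second, for $g\in\mathrm{Gal}(L_m/L)$, the section $g\phi_m$ is the part of $\phi$ where $\mathbf x\equiv\epsilon(g)\bmod p^m$, and $ge_0^\vee=\epsilon(g)^{-1}e_0^\vee$. Hence
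\[
\phi\,\mathbf x^{-1}\otimes e_0^\vee\equiv\sum_g g(\phi_m\otimes e_0^\vee)\pmod{p^m}.
\]
Over $L_m$, the class $\{\zeta_m\}\otimes e_0^\vee$ modulo $p^m$ is the character $(\epsilon-1)/p^m\equiv p^{-m}\log\epsilon$. It follows that $p^Ar'$ is congruent modulo $p^m$ to the integral class
\[
-\mathrm{cores}_{L_m/L}\bigl(F_m(T',\zeta_m^{-1})\,\{T'\}\cup p^{-m}\log\epsilon\bigr).
\]
After inverting $p$, this class is $-p^{-m}\,\mathrm{Tr}_{L_m/L}F_m(T',\zeta_m^{-1})\,\{T'\}\cup\log\epsilon$. Now compare with \eqref{eq:form}, apply Lemma \ref{le:disc} to $D'$, and let $m\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:criterion}]
By (G2) and Poincar\'e duality, the $\sigma$-isotypic summand of the source of $\HT$ is
\[
H^1(\Q_p,(\rho'\otimes\rho)^\vee(1-n))\otimes\sigma .
\]
Since $\HT$ is equivariant, there is a linear form $\mathbf e$ on the first factor such that $\langle\HT(r(\phi)),\beta\rangle=\mathbf e(\langle r(\phi),\beta\rangle)$ for all $\phi$ and $\beta$. By Lemma \ref{le:special} and Theorem \ref{th:rec}, the value of $\mathbf e$ on the localization of $\bk_x(a)$ is a nonzero multiple of the period of $a\otimes\psi$.

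By (A2), the period is a product of nonzero local forms. Away from $u$, these are nonzero on $K^\circ$-fixed vectors, because $\cI_w>0$. At $u$, both representations are unitary principal series. The integral over the open orbit is therefore absolutely convergent \cite[Proposition 1.4]{LLSS}. It defines an invariant form that is nonzero on $\psi$, and by uniqueness it is the local factor. Hence $\bk_x(a)\neq0$ for some $a$.
\end{proof}

\section{An analytic family containing all slopes}\label{s:family}

In this section, we prove the following dichotomy.

\begin{proposition}\label{pr:family}
There are finitely many subsets $\cC_i\subset\bigcup_k\cF_k$ with the following properties.
\begin{enumerate}
\item All but $O(k^{n-1})$ members of $\cF_k$ lie in some $\cC_i$.
\item The members of $\cC_i$ have the same class at each $w\in\Sigma\setminus\{v\}$. Moreover $\#(\cC_i\cap\cF_k)\gg k^n$ for all large $k$ in some arithmetic progression.
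\item For each $i$ and each $\sigma\in\cF'_l$, either the period of $(\sigma,\pi)$ vanishes for all $\pi\in\cC_i$, or $L(\frac12,\pi\times\sigma^\vee)\neq0$ for all but $O_\sigma(k^{n-1})$ of the $\pi\in\cC_i\cap\cF_k$.
\end{enumerate}
\end{proposition}

We treat one collection $\mathfrak c$ of classes at $\Sigma\setminus\{v\}$ at a time. Let $I(\lambda)$ be the corresponding family of representations, where $\lambda$ is now allowed to be nonunitary. In forming spaces of forms below, we shrink $K$ so that every subquotient of every $I(\lambda)$ has nonzero fixed vectors.

Choose $\C\simeq\C_\ell$ so that $\tau$ induces $v$, and let $v_0\notin\Sigma$ be the place induced by $\tau_0$. Identify $G_v$ with $\GL_{n+1}(\Q_\ell)$ so that $\Pol_k$ is the space of homogeneous polynomials of degree $k$ in the row vector $z=(z_0,\dots,z_n)$, with $(gP)(z)=P(zg)$. The projection $\Pol_k\to\Pol'_l$ takes the Taylor coefficients of order $l$ in $z_0,\dots,z_{n-1}$ at the point $e=(0,\dots,0,1)$.

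We use the types of \cite{Roc}. There are an open compact subgroup $J\subset\GL_{n+1}(\Z_\ell)$, consisting of matrices that are diagonal modulo $\ell^2$, and a character $\chi_J$ of $J$ with the following properties. An irreducible representation has type $\chi$ if and only if it contains $\chi_J$, and the $\chi_J$-eigenspace is then a line. Let $\mathbf t_a$ be the diagonal matrix with $\ell$ in position $a$ and $1$ elsewhere. The Hecke operators $U_a^\pm=[J\mathbf t_a^{\pm1}J]$ on $\chi_J$-eigenvectors satisfy $U_a^+U_a^-=\ell^n$, because the $\chi_a$ are distinct.

Let $\cS_k\subset\cA_k$ be the space of $K^v$-fixed $\chi_J$-eigenvectors, and put $\cS(\pi)=\pi\cap\cS_k$. Let $\cH$ be the Hecke algebra away from $v$ and $v_0$, and let $\mathbb T\subset\cH$ be its part away from $\Sigma$.

Put $Q=\{\nu\in\Z^{n+1}:\sum\nu_a=0\}$. Given $h$, let $\cB$ be the Banach space of Laurent series $b=\sum_{\nu\in Q}b_\nu z^\nu$ with $b_\nu\in\C_\ell^h$ tending to zero. For $s\in\Z^{n+1}$ with $|s|=\sum s_a=k$, we have $z^{-s}\Pol_k^h\subset\cB$. Fix a residue class $\bar s$ of $s$ modulo $\ell-1$, and put $R_0=\C_\ell\langle s_0,\dots,s_n\rangle$.

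Consider a family of linear maps from $\Pol_k^h$ to itself, or to $\C_\ell$, indexed by $k$. We call it \emph{analytic} if there is a bounded $R_0$-linear map on $\cB\widehat\otimes R_0$ that induces it on $z^{-s}\Pol_{|s|}^h$ for every integral $s$ in the class $\bar s$.

Let $j\in\GL_{n+1}(\Z_\ell)$ be diagonal modulo $\ell$. Then $j$ acts analytically, with norm one. Indeed $jz_a=z_a\theta_a$, where $\theta_a$ is congruent modulo $\ell$ to a root of unity $\xi_a\in\mu_{\ell-1}$. Since $\ell$ is odd, $\theta_a^{s_a}=\xi_a^{\bar s_a}\exp(s_a\log(\theta_a/\xi_a))$ converges on the closed unit disc.

\begin{lemma}\label{le:analytic}
For some $h$ there are embeddings $\cS_k\subset\Pol_k^h$ with the following properties, for every $\bar s$.
\begin{enumerate}
\item The subspace $\cS_k$ is the common kernel of a set of analytic maps.
\item Each element of $\cH$ acts by the restriction of an analytic map. Moreover $U_a^\pm=\mathbf t_a^{\pm1}\Theta_a^\pm$ with $\Theta_a^\pm$ analytic.
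\item Let $\sigma\in\cF'_l$, and let $\beta\in\sigma^\vee$ be spherical at $v_0$. Let $g\in G_f$ satisfy $g_{v_0}=1$ and $eg_v=(1,\dots,1)$. Then $f\mapsto\langle\res(gf),\beta\rangle$ is the restriction of an analytic functional.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply (M1) and (M2) at $\ell$, and write $\mathcal X$ for the integral model. Let $E_0$ be $W[1/\ell]$ with the values of $\chi_J$ adjoined, and put
\[
\Pi=\Bigl(\varprojlim_m\varinjlim_{K_v}H^0(\mathcal X_{K^vK_v}/\ell^m,\Omega^n)\Bigr)\otimes_WE_0 .
\]
By \'etale descent, $\cS_k$ is the scalar extension to $\C_\ell$ of the $\chi_J$-eigenspace in $\Pi\otimes\Pol_k$. Modulo the uniformizer, the invariants of an open pro-$\ell$ subgroup in $\Pi$ have finite dimension. So finitely many continuous functionals $\mu_1,\dots,\mu_h$ define a closed equivariant embedding $\Pi\to C(J,E_0)^h$. By the Hahn--Banach theorem, every continuous functional on $\Pi$ has the form $\mu=\sum_i\int_J\mu_i\circ j\,dm_i(j)$, with bounded measures $m_i$.

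Send $f\in\cS_k$ to the tuple of the $f_i=(\mu_i\otimes1)f$. Then
\begin{equation}\label{eq:mu}
(\mu\otimes1)f=\sum_i\int_J\chi_J(j)\,j^{-1}f_i\,dm_i(j),
\end{equation}
and the right side is analytic. A tuple comes from $\cS_k$ exactly when the right side vanishes for all $(m_i)$ that represent $\mu=0$. This proves (1).

The assertion on $\cH$ follows from \eqref{eq:mu}. For $\mathbf t=\mathbf t_a^{\pm1}$, the $i$-th component of $[J\mathbf tJ]f$ is a finite linear combination of terms
\[
\mathbf t\cdot(\mathbf t^{-1}j\mathbf t)\bigl((\mu_i\circ j\mathbf t)\otimes1\bigr)f,\qquad j\in J .
\]
The matrix $\mathbf t^{-1}j\mathbf t$ is diagonal modulo $\ell$, which proves (2).

For (3), let $\Pi'$ be the analogue of $\Pi$ for $\Omega^n_X|_Y$. The form $\res(gf)$ lies in a finite-dimensional subspace of $\Pi'\otimes\Pol'_l$ that does not depend on $k$. Our functional is therefore a fixed linear combination of derivatives at the point $eg_v=(1,\dots,1)$ of polynomials $(\mu\otimes1)f$. Taking such a derivative is analytic.
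\end{proof}

Let $C\geq1$ be a power of $\ell$ that bounds the norms of all the $\Theta_a^\pm$. Take $\pi\in\cF_k$ of class $\mathfrak c$, and let $u_a^\pm$ be the eigenvalue of $U_a^\pm$ on $\cS(\pi)$. Choose a nonzero element of $\cS(\pi)$, and let $s=s(\pi)$ be the exponent of a monomial whose coefficient has the largest norm. Put $\alpha_a^\pm=\ell^{\mp s_a}u_a^\pm$. Every $b\in z^{-s}\cS(\pi)$ satisfies
\begin{equation}\label{eq:eigen}
\ell^{\pm\nu_a}(\Theta_a^\pm b)_\nu=\alpha_a^\pm b_\nu\qquad(\nu\in Q).
\end{equation}
Taking $\nu=0$ for the chosen element shows that $|\alpha_a^\pm|\leq C$. So $\pi$ defines a point of the affinoid
\[
\Sp R=\{(s,\alpha^+,\alpha^-):|s_a|\leq1,\ |\alpha_a^\pm|\leq C,\ \alpha_a^+\alpha_a^-=\ell^n\}.
\]
In particular, $s_a$ differs from the valuation of $u_a^+$ by a bounded amount.

Fix an integer $r$ with $\ell^{r-n}>C^2$. We claim that only $O(k^{n-1})$ of these $\pi$ have some $s_a<r$. For such a $\pi$, the valuation of $u_a^+$ is bounded. In the monomial basis, a row of $\mathbf t_a\Theta_a^+$ whose monomial has degree $i$ in $z_a$ has valuation at least $i-O(1)$. There are $O(k^{n-1})$ such rows for each $i$. By considering exterior powers, the valuations of any $N$ eigenvalues add up to at least $cN^2/k^{n-1}-O(N)$, with $c>0$. The claim follows.

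We discard these $\pi$ and fix $\bar s$. Let $\mathcal Y$ be the set of the remaining $\pi$, of all weights, with $s(\pi)$ in the class $\bar s$. Each bounded $R$-linear functional on $\cB\widehat\otimes R$ specializes to a functional on $\cS(\pi)$ for $\pi\in\mathcal Y$. Let
\[
M\subset\prod_{\pi\in\mathcal Y}\cS(\pi)^*
\]
be the $R$-module of the families obtained in this way. It is stable under $\cH$. Let $A$ be the image of $R\otimes\mathbb T$ in $\End_R(M)$. Each $\pi\in\mathcal Y$ gives a character $y_\pi$ of $A$. We call a character $y$ of $A$ \emph{integral} if $s(y)$ lies in $\Z^{n+1}$, belongs to the class $\bar s$, and has all entries at least $r$.

\begin{lemma}\label{le:finite}
The module $M$ is finite over $R$, and $A$ is a reduced affinoid algebra in which the $y_\pi$ are Zariski dense. For integral $y$, the dual of the fiber $M_y$ is identified with a nonzero $\cH$-submodule $\cS_y\subset\cS_{|s(y)|}$ of bounded dimension. On $\cS_y$, the algebra $\mathbb T$ acts through $y$, and $U_a^\pm$ acts by $\ell^{\pm s_a}\alpha_a^\pm$. Moreover $\cS(\pi)\subset\cS_{y_\pi}$.
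\end{lemma}

\begin{proof}
Let $\Delta\subset Q$ be the finite set where all $|\nu_a|\leq r$, and let $\pr_\Delta$ be the corresponding truncation. For each $\nu\notin\Delta$, choose $a$ and a sign with $\pm\nu_a>r$. Define an operator $\Psi$ on $\cB\widehat\otimes R$ by
\[
(\Psi b)_\nu=\ell^{\pm\nu_a}(\alpha_a^\pm)^{-1}(\Theta_a^\pm b)_\nu\quad(\nu\notin\Delta),\qquad(\Psi b)_\nu=0\quad(\nu\in\Delta).
\]
Its norm is less than one. By \eqref{eq:eigen}, every $b\in z^{-s}\cS(\pi)$ satisfies $b=(1-\Psi)^{-1}\pr_\Delta b$. Hence every functional $m$ has the same image in $M$ as $m\circ(1-\Psi)^{-1}\pr_\Delta$. So $M$ is generated by the coefficients indexed by $\Delta$. It follows that $A$ is finite over $R$. The characters $y_\pi$ embed $A$ in a product of fields, which gives the remaining assertions on $A$.

Let $y$ be integral, and let $\theta$ be a linear form on $M_y$. Its values on the coefficients indexed by $\Delta$ form a Laurent polynomial $b_\Delta$. Put $b=(1-\Psi_y)^{-1}b_\Delta$. By the previous paragraph, $\theta(m)=m_y(b)$ for every functional $m$. Since all $s_a\geq r$, we have $b_\Delta\in z^{-s}\Pol_{|s|}^h$. This finite-dimensional space is stable under $\Psi_y$, so it contains $b$.

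Every functional that vanishes in $M$ vanishes on $b$. Apply this to the coefficients of the maps in Lemma \ref{le:analytic}(1) and to \eqref{eq:eigen}. We find that $z^sb$ lies in $\cS_{|s|}$ and has the stated eigenvalues. The map $\theta\mapsto z^sb$ is injective and $\cH$-equivariant. Its source is nonzero because $M$ is a faithful $A$-module. The last assertion holds because evaluation at a vector of $\cS(\pi)$ is a linear form on $M_{y_\pi}$.
\end{proof}

Since $\cS_k$ has finite dimension, the fibers of $s\colon\Sp A\to\Sp R_0$ through integral points are finite. These points are dense, so $\dim A\leq n+1$.

\begin{lemma}\label{le:count}
A closed subset $Z\subset\Sp A$ of dimension at most $n$ contains $O(k^{n-1})$ integral points with $|s|=k$.
\end{lemma}

\begin{proof}
By Noetherian induction, we may assume that $Z$ is irreducible of dimension $m$ with dense integral points, and we may ignore any proper closed subset. The fibers through integral points are finite, so $ds$ has generic rank $m$ on $Z$. If $|s|$ is constant on $Z$, there is nothing to prove. Otherwise $|s|$ and $m-1$ of the coordinates $s_a$ define a generically \'etale map on $Z$. The number of isolated points in the fibers of a morphism of affinoids is bounded \cite{Lip}. This gives the bound $O(k^{m-1})$.
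\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:family}]
Let $Z$ be an irreducible component of $\Sp A$ of dimension $n+1$. Choose a dense Zariski open subset $Z^\circ$ on which $s$ is \'etale and $M|_Z$ is free. Let $\cC_Z$ be the set of $\pi\in\bigcup_k\cF_k$ of class $\mathfrak c$ such that $\cS(\pi)\subset\cS_y$ for some integral $y\in Z^\circ$. We take for the $\cC_i$ all the sets $\cC_Z$, as $\mathfrak c$, $\bar s$ and $Z$ vary. Part (1) follows from Lemmas \ref{le:finite} and \ref{le:count}.

For (2), put $d=\dim I(\lambda)^K$. Let $\mathfrak a$ be the common annihilator of the $I(\lambda)^K$ in the Hecke algebra at $\Sigma\setminus\{v\}$. It kills $M$, and hence every $\cS_y$. A simple module killed by $\mathfrak a$ is a subquotient of the universal family $I(\lambda^{\rm univ})^K$, since that family is faithful modulo $\mathfrak a$ and finite over the Bernstein center. By the Artin--Rees lemma, it is then a subquotient of some $I(\lambda)^K$.

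Pick $\pi\in\mathcal Y$ with $y_\pi\in Z^\circ$. By the Amitsur--Levitzki theorem, some element of this Hecke algebra is nonzero on $\cS(\pi)$ and kills every module of dimension less than $d$. This element is nonzero on $M_y$ for all $y\in Z^\circ$ near $y_\pi$. For such integral $y$, the semisimple module $\cS_y$ has a simple submodule of dimension at least $d$. By (A1), this submodule is $\cS(\pi')$ for a constituent $\pi'$ of type $\chi$, and the component of $\pi'$ at $\Sigma\setminus\{v\}$ is a full $I(\lambda)$. If $\pi'$ is tempered, then $\lambda$ is unitary and $\pi'\in\cC_Z$.

By the inverse function theorem, the points near $y_\pi$ cover an $\ell$-adic ball around $s(\pi)$. They include $\gg k^n$ integral points with $|s|=k$, for all large $k$ in a progression. Each $\pi'$ determines $s$ up to bounded ambiguity. Only $o(k^n)$ of the $\pi'$ are nontempered, by Lemma \ref{le:planch}(3). This proves (2).

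For (3), the functionals of Lemma \ref{le:analytic}(3) define elements of $M$. Suppose first that one of them is not identically zero on $Z^\circ$. By Lemma \ref{le:count}, it is nonzero on $\cS_y$ for all but $O_\sigma(k^{n-1})$ of the integral $y\in Z^\circ$ of weight $k$. If $\cS(\pi)\subset\cS_y$ for such a $y$, then some constituent with the same parameter as $\pi$ has nonzero period against $\sigma$. By (A1) and (A2), $L(\frac12,\pi\times\sigma^\vee)\neq0$.

Suppose now that all these functionals vanish on $Z^\circ$, and let $\pi\in\cC_Z$. The vectors $g_vf$, with $f$ a $\chi_J$-eigenvector and $eg_v=(1,\dots,1)$, span a nonzero subspace of $\pi_v$ that is stable under the mirabolic subgroup. Such a subspace contains the compactly supported functions in the Kirillov model \cite{Ber}. The Rankin--Selberg integral at $\frac12$ is nonzero on these functions, and it is the local invariant form at $v$. The local form at $v_0$ is nonzero on spherical vectors. By the factorization in (A2), the period of $(\sigma,\pi)$ must therefore vanish.
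\end{proof}

\section{Periods between families of positive density}\label{s:corr}

In this section, we show that periods cannot vanish on a product of two large families.

\begin{proposition}\label{pr:corr}
Let $k_r\to\infty$. Let $\cC_r\subset\cF_{k_r}$ and $\cE_r\subset\bigcup_{l\leq k_r}\cF'_l$ each have $\gg k_r^n$ members, and suppose that all pairs in $\cE_r\times\cC_r$ are distinguished. Then, for some $r$, some pair in $\cE_r\times\cC_r$ has nonzero period.
\end{proposition}

We may assume that the members of $\cC_r$ have a common central character. All limits in $r$ are taken along a fixed nonprincipal ultrafilter. Let $\cM$ be the tracial ultraproduct of the algebras $\End(\Pol_{k_r})$. It is a von Neumann algebra with a normalized trace $\tr$. Let $L^2$ be its completion for $\langle B,B'\rangle=\tr(BB'^*)$. The group $G(F_\tau^+)=\mathrm U(n+1)$ maps to the unitary group of $\cM$. We write $\PU$ for its adjoint group.

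Let $\phi$ and $\phi'$ run over orthonormal bases of the vectors of level $K^\circ$ in the members of $\cC_r$ and $\cE_r$. Put
\[
\cK(g,g')=\Bigl(\sum_\phi\phi(g)\phi(g')^*\Bigr)_r,\qquad
\cK'(h,h')=\Bigl(\sum_{\phi'}\phi'(h)\phi'(h')^*\Bigr)_r .
\]
By \eqref{eq:mean}, the evaluation maps $\phi\mapsto\phi(g)$ are bounded and equicontinuous in operator norm, uniformly in $r$. So $\cK$ and $\cK'$ are bounded continuous functions with values in $\cM$. With $D_r=\dim\Pol_{k_r}$, we have
\begin{equation}\label{eq:sum}
\lim_r\frac1{D_r}\sum_{\phi,\phi'}\Bigl|\int_{\Gamma_H\backslash\mathbf H}\langle\phi(h),\phi'(h)\rangle\,dh\Bigr|^2
=\iint\langle\cK(h,h'),\cK'(h,h')\rangle\,dh\,dh' .
\end{equation}
Our aim is to show that this number is positive.

The operators $E_{ab}=k^{-1}z_a\partial/\partial z_b$ on $\Pol_k$ are bounded. In $\cM$ they commute and satisfy
\[
E_{ab}^*=E_{ba},\qquad\sum_aE_{aa}=1,\qquad E_{ab}E_{cd}=E_{ad}E_{cb}.
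\]
They therefore generate a copy of $C(\PP)$, where $\PP=\PP^n(\C)$, and the trace restricts to the invariant measure. Left and right multiplication make $L^2$ a module over $C(\PP\times\PP)$. Each $B\in L^2$ thus has a spectral measure on $\PP\times\PP$, and both marginals of this measure are absolutely continuous.

Let $Z\subsetneq\PP\times\PP$ be an irreducible real algebraic subset. Denote by $\cN_Z$ the closed subspace of the $B$ whose measure is carried by $Z$ and vanishes on all proper algebraic subsets of $Z$. These subspaces are mutually orthogonal and are permuted by $\PU\times\PU$. By induction on the dimension, their Hilbert sum $\cN$ contains every $B$ whose measure is carried by a proper algebraic subset.

For the conjugation action of $\PU$, the isotypic projections are bounded in operator norm, so they pass to $\cM$ and to $L^2$. Let $\cQ\subset L^2$ be the closed span of their images. On a fixed isotypic part, commutators with the $E_{ab}$ are $O(1/k)$. Hence $\cQ$ commutes with $C(\PP)$. For $\delta\in\PU$, the space $\cQ\delta$ therefore lies in $\cN_Z$, where $Z$ is the graph of $\delta$. In particular the spaces $\cQ\delta$ are mutually orthogonal, and $\tr g=0$ for noncentral $g$.

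From now on, $w$ tends to infinity through the places of $F$ that are split over $F^+$. Let $T_w=K_w\,\mathrm{diag}(\varpi_w,1,\dots,1)K_w$, and let $d_w$ be its degree. For a compact subset $\mathbf C\subset\mathbf G$, put $\Omega_w=\Gamma\cap\mathbf CT_w$. The map $\Omega_w\to\PU$ has fibers of bounded size. A \emph{Hecke sum} is a sequence
\[
a_w=d_w^{-1/2}\sum_{\gamma\in\Omega_w}c_{w,\gamma}\,\gamma\in\cM
\]
with bounded coefficients $c_{w,\gamma}$.

\begin{lemma}\label{le:hecke}
Hecke sums are bounded in $\cM$. Moreover, there are numbers $\epsilon_w\to0$ such that every nonnegative matrix coefficient $\Phi(g)=\langle gx,x'\rangle$ of a unitary representation of $\PU$ satisfies
\[
d_w^{-1}\sum_{\gamma\in\Omega_w}\Phi(\gamma)\ll\int_{\PU}\Phi+\epsilon_w\|x\|\|x'\| .
\]
In particular $\#\Omega_w\ll d_w$, and only $o(d_w)$ elements of $\Omega_w$ map into a given closed null subset of $\PU$.
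\end{lemma}

\begin{proof}
Choose $b\geq0$ in $C_c^\infty(\mathbf G)$ so large that $m_w(\gamma)=\langle R(T_w)b,b(\gamma\,\cdot)\rangle$ is at least $1$ on $\Omega_w$ for all large $w$. Convolution by $m_w$ on $\ell^2(\Gamma)$ factors, by fixed bounded maps, through $R(T_w)$ on $L^2(\mathbf G)$. So it has norm $O(d_w^{1/2})$, and the same holds for any function dominated by $m_w$. The trace of $\cM$ is supported on the center of $\Gamma$, which is amenable. Hence the representation of $\Gamma$ in $\cM$ is weakly contained in the regular one. This proves the first assertion.

The sum $\sum m_w(\gamma)\Phi(\gamma)$ is a matrix coefficient of $R(T_w)$ between the Poincar\'e series formed from $b\otimes x$ and $b\otimes x'$. The invariant parts of $x$ and $x'$ contribute $O(d_w\int\Phi)$. The other parts give automorphic forms orthogonal to the characters. On such forms the norm of $d_w^{-1}R(T_w)$ tends to zero uniformly \cite{COU}. This proves the inequality, and the last assertions follow by the Peter--Weyl theorem.
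\end{proof}

\begin{lemma}\label{le:mix}
Let $B\in\cN$ be orthogonal to $\cQ\delta$ for all $\delta\in G^{\rm ad}(F^+)$. Then $\langle a_wB'a_w'^*,B\rangle\to0$ for all $B'\in L^2$ and all Hecke sums $a_w,a'_w$.
\end{lemma}

\begin{proof}
By boundedness, we may assume that $B\in\cN_Z$ and $B'\in\cN_{Z'}$. Only pairs $(\gamma,\gamma')$ that carry $Z'$ to $Z$ contribute. In $\PU^2$, these pairs lie in a coset $\Lambda\cdot(\gamma_0,\gamma'_0)$, where $\Lambda$ is the stabilizer of $Z$ in the image of $\Gamma^2$. The closure $\overline\Lambda$ is a proper subgroup, since it preserves $Z$.

Suppose that the first projection of $\overline\Lambda$ is proper. Then only $o(d_w)$ elements $\gamma$ contribute. The corresponding part of $a_w$ is bounded in $\cM$ and tends to zero in $L^2$. It therefore tends to zero strongly, and we are done. The same applies to the second projection.

Otherwise, since $\PU$ is simple, $\overline\Lambda$ is the graph of an automorphism $\theta$. This automorphism is defined over $F^+$, because $\Lambda$ is Zariski dense in its graph. Let $\mathrm{SU}(n+1)$ act on $\End(\Pol_{k_r})$ by $A\mapsto gA\theta(g)^{-1}$. We claim that every isotypic projection of $B$ for this action vanishes. If $\theta$ is conjugation by $\delta\in G^{\rm ad}(F^+)$, the isotypic parts lie in $\cQ\delta^{-1}$. If $\theta$ is outer, the representation is $\Pol_k\otimes\Pol_k$. Its constituents have highest weights $(2k-j,j,0,\dots,0)$ with $j\leq k$, and their dimensions tend to infinity since $n\geq2$. This proves the claim.

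Represent $B$ and $B''=\gamma_0B'\gamma_0'^{-1}$ by sequences $B_r$ and $B''_r$, and put $\Phi_r(g)=|\langle gB''_r\theta(g)^{-1},B_r\rangle|^2$. By Schur orthogonality and the claim,
\[
\int_{\PU}\Phi_r\leq\sum_\varrho\frac{\|B''_{r,\varrho}\|^2\|B_{r,\varrho}\|^2}{\dim\varrho}\longrightarrow0,
\]
where $\varrho$ runs over the irreducible representations. Each $\gamma$ has boundedly many partners $\gamma'$. By the Cauchy--Schwarz inequality and Lemma \ref{le:hecke},
\[
|\langle a_wB'a_w'^*,B\rangle|^2\ll\lim_rd_w^{-1}\sum_{\gamma\in\Omega_w}\Phi_r(\gamma\gamma_0^{-1})\ll\epsilon_w .\qedhere
\]
\end{proof}

Define functions on $\mathbf G$ and $\mathbf H$ by
\[
c(x)=\lim_r\frac1{D_r}\sum_\phi\langle R(x)\phi,\phi\rangle,\qquad
c'(x)=\lim_r\frac1{D_r}\sum_{\phi'}\langle R(x)\phi',\phi'\rangle .
\]

\begin{lemma}\label{le:kernel}
If $B\in L^2$ commutes with $E_{nn}$, then
\[
\langle\cK(g,g'),B\rangle=\sum_{\gamma\in\Gamma_H}c(g'^{-1}\gamma^{-1}g)\,\langle\gamma,B\rangle .
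\]
\end{lemma}

\begin{proof}
Put $\cK_w(g,g')=d_w^{-1}\sum\cK(gs,g's')$, where $s$ and $s'$ run over $T_w/K_w$. Let $\mathfrak F$ be a relatively compact fundamental domain for $\Gamma$. By \eqref{eq:mean},
\begin{equation}\label{eq:Kw}
\cK_w(g,g')=\iint_{\mathfrak F^2}a_w(g,y)\,\cK(y,y')\,a_w(g',y')^*\,dy\,dy' .
\end{equation}
Here $a_w(g,y)=d_w^{-1/2}\sum_\gamma(f_0*1_{T_w})(g^{-1}\gamma y)\gamma$ is a Hecke sum, bounded uniformly in $y$.

\emph{Step 1: $\cK_w(g,g')\to\cK(g,g')$ weakly.} Each $\phi$ is an eigenvector of $T_w$. Also $T_w^*T_w=d_w+T'_w$, where $T'_w$ is the double coset of $\mathrm{diag}(\varpi_w,1,\dots,1,\varpi_w^{-1})$. Hence
\[
\cK_w(g,g')-\cK(g,g')=\int_{\mathfrak F}b_w(y)\cK(y,g')\,dy,\qquad
b_w(y)=d_w^{-1}\sum_\gamma(f_0*1_{T'_w})(g^{-1}\gamma y)\gamma .
\]
The elements $b_w(y)$ are bounded in $\cM$, by the proof of Lemma \ref{le:hecke}. Their supports leave every finite subset of $\Gamma$ modulo its center. So they tend to zero weakly.

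\emph{Step 2: the projection of $\cK(g,g')$ to $\cQ$ is the scalar $c(g'^{-1}g)$.} Fix $x\in\mathbf G$ and put $\psi(g)=\pr_\cQ\cK(gx,g)$. Expand \eqref{eq:Kw} at $(gx,g)$ as a sum over pairs $(\gamma,\gamma')$.

The pairs with $\gamma^{-1}\gamma'\in K_w$ at $w$ are those with $s=s'$. They are $O(d_w)$ in number, and their contribution to $\pr_\cQ\cK_w(gx,g)$ is $d_w^{-1}T_w\psi(g)$.

The other pairs, followed by $\pr_\cQ$, define uniformly bounded operators on $L^2$. These operators kill the orthogonal complement of $\bigoplus_{\delta\in\Gamma}\cQ\delta$. For large $w$ they also kill any given $\cQ\delta$. Indeed, a contributing pair has $\gamma^{-1}\gamma'$ equal to $\delta$ modulo the center, with unit determinant at $w$, and so $\gamma^{-1}\gamma'\in K_w$. Hence these operators tend to zero strongly.

By Step 1, we conclude that $d_w^{-1}T_w\psi\to\psi$ weakly. The operators $d_w^{-1}T_w$ tend to zero on the complement of the characters. On a nontrivial character, their eigenvalues do not tend to $1$, by Hecke's equidistribution theorem. So $\psi$ is constant and its value is $\PU$-invariant. This value is therefore the scalar $\int\tr\cK(gx,g)\,dg=c(x)$.

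\emph{Step 3.} The spectral measure of $B$ is carried by the proper algebraic set $\{(z,z'):E_{nn}(z)=E_{nn}(z')\}$. So $B\in\cN$. Let $\delta\in G^{\rm ad}(F^+)$. The projection of $B$ to $\cQ\delta$ vanishes unless $\delta$ preserves the function $E_{nn}$, and hence the line $F\cdot1$. In that case, represent $\delta$ by a rational similitude and scale it to fix the vector $1$. This shows that $\delta$ comes from $\Gamma_H$.

By Lemma \ref{le:mix}, \eqref{eq:Kw} and Step 1, only the components of $B$ in the spaces $\cQ\gamma$ with $\gamma\in\Gamma_H$ pair with $\cK(g,g')$. Since $\cK(g,g')\gamma^{-1}=\cK(g,\gamma g')$, Step 2 gives the formula.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:corr}]
Each $\phi'$ takes values in a single $\Pol'_l$, so $\cK'(h,h')$ commutes with $E_{nn}$. Insert Lemma \ref{le:kernel} into \eqref{eq:sum} and unfold; Bessel's inequality gives absolute convergence. The result is $\int_{\mathbf H}c\,\overline{c'}$.

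At $\tau_0$, the factor of $c$ is the matrix coefficient of the lowest weight vector, and the factor of $c'$ is its restriction to $H$. So the archimedean integral is positive. Let $c_f$ and $c'_f$ be the finite parts. It remains to bound $\int_{H_{\Sigma'}}c_f\overline{c'_f}$ from below as the finite set $\Sigma'\supset\Sigma$ grows.

The limits of the measures $D_r^{-1}\sum_{\pi\in\cC_r}\delta_\pi$ and $D_r^{-1}\sum_{\sigma\in\cE_r}\delta_\sigma$ are nonzero. By Lemma \ref{le:planch}, they have the form $\varphi\mu$ and $\varphi'\mu'$ with $\varphi,\varphi'$ bounded. Temperedness allows us to use dominated convergence on $H_{\Sigma'}$. With Lemma \ref{le:local}(3), we get
\begin{equation}\label{eq:lower}
\int_{H_{\Sigma'}}c_f\overline{c'_f}
=\lim_r\frac1{D_r^2}\sum_{\pi,\sigma}\prod_{w\in\Sigma'}\cI_w(\pi_w,\sigma_w)
\gg\iint\varphi\,\varphi'\prod_{w\in\Sigma'\setminus\Sigma}\cI_w\;d\mu\,d\mu',
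\end{equation}
with a constant independent of $\Sigma'$.

For $w\notin\Sigma$, put $\nu_w=\cI_w\cdot(\mu_w\otimes\mu'_w)$. By Plancherel inversion, $\int\Phi_\sigma\,d\mu'_w$ is the indicator function of $K'_w$, and so is the restriction of $\int\Phi_\pi\,d\mu_w$ to $H_w$. Hence $\nu_w$ is a probability measure with marginals $\mu_w$ and $\mu'_w$. Put $\nu=\prod\nu_w$. By martingale convergence, the right side of \eqref{eq:lower} tends to $\int\varphi\varphi'\,d\nu$.

We show that this integral is positive. By martingale convergence again, there are a finite set of coordinates and sets $A,A'$ of positive measure in those coordinates with the following property. Conditionally on a point of $A$, the event $\varphi>0$ has probability greater than $2/3$, and likewise for $A'$ and $\varphi'$. In view of the marginals of $\nu$, both events hold with conditional probability greater than $1/3$ over each point of $A\times A'$. Finally $\nu(A\times A')>0$, because each $\cI_w$ is positive. So \eqref{eq:sum} is positive.
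\end{proof}

\section{Proof of Theorem \ref{th:main}}

In this section, we combine the preceding results.

\begin{proof}[Proof of Theorem \ref{th:density}]
Take the sets $\cC_i$ of Proposition \ref{pr:family}. By Lemma \ref{le:local}(2), a given $\sigma$ satisfies the local condition of distinction with all members of $\cC_i$ or with none. Let $\cE_i$ be the set of $\sigma$ that satisfy it and have zero period with every member of $\cC_i$.

Suppose that $\cE_i$ is not negligible. Then it has $\gg x_r^n$ members with $l\leq x_r$, along some sequence $x_r\to\infty$. By Proposition \ref{pr:family}(2), we can choose $k_r\in[x_r,2x_r]$ with $\#(\cC_i\cap\cF_{k_r})\gg k_r^n$. This contradicts Proposition \ref{pr:corr}. Hence $\cE=\bigcup_i\cE_i$ is negligible. For $\sigma\notin\cE$, the bound follows from parts (1) and (3) of Proposition \ref{pr:family}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main} and Corollary \ref{co:main}]
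The nonvanishing at $x(\sigma,\pi)$ follows from Theorems \ref{th:criterion} and \ref{th:density}.

Let $\mathcal D$ be the module of ordinary distributions, and $\Lambda$ the Iwasawa algebra of weights. The module $\mathcal D$ is locally free over $\Lambda$, and by (G1) its quotients have no Galois invariants \cite[Proposition 4.10, Lemma 4.14]{Liu}. Hence $H^1(F,\mathcal D)$ is torsion free over $\Lambda$. The Hecke submodule generated by $\bk$ is therefore supported on a union of irreducible components. Its support contains $x(\sigma,\pi)$, which gives the component $\mathscr C$.

Galois cohomology commutes with specialization on a dense open subset of $\mathscr C$. At a classical point of trivial weight at $u$, the specialization of $\bk$ is by construction the projection of the Abel--Jacobi class of a diagonal cycle. This proves part (1) of the corollary. Part (2) is \cite[Theorem 11.5(2)]{Liu}, whose nonvanishing hypothesis has now been verified.
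\end{proof}

\end{document}
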